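\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{notation*}{Notation}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Affine Surfaces in Four-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

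\begin{abstract}
We show that every smooth affine surface over the algebraic closure of a finite field has a closed embedding in $\A^4$. The same holds for surfaces with isolated singularities whose tangent spaces have dimension at most four. This is optimal, and it lowers the classical bound of five, which cannot be lowered over $\C$. We remove the double points of a general map by an algebraic Whitney move, and use primitive roots to get past the triple points that obstruct the move.
\end{abstract}

\maketitle

\section{Introduction}

How many functions are needed to generate the coordinate ring of a smooth affine variety $X$ of dimension $d$? Over an infinite field, general projection shows that $2d+1$ are enough \cite{Holme,Kaliman,Srinivas}. A general map to $\A^{2d}$ fails to be an embedding only because of finitely many double points. In other categories the extra dimension can be saved: smooth $d$-manifolds embed in $\mathbb R^{2d}$ \cite{Whitney}, and Stein manifolds of dimension $d\geq2$ embed in $\C^{2d}$ \cite{Forster}. For affine varieties there is an obstruction. If $X$ embeds in $\A^{2d}$, then the top Segre class of its cotangent bundle vanishes in the Chow group of zero-cycles. Bloch, Murthy and Szpiro \cite{BMS} used this to find, in every dimension $d$, smooth complex affine varieties which do not embed in $\A^{2d}$ (see \cite{SrinivasSurvey,FvS} for accounts of the problem).

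This leaves open whether the double points can be removed when the obstruction vanishes. The question is sharpest over the algebraic closure $\Fp$ of a finite field, where the group containing the obstruction is zero for $d\geq 2$ (see Theorem \ref{thmCI}). Its first case reads: \emph{Does every smooth affine surface over $\Fp$ embed in $\A^4$?} To our knowledge, five has remained the best general bound. Here we answer the question affirmatively, for every prime $p$. More generally, we prove that an affine surface over $\Fp$ with isolated singularities embeds in $\A^4$ if and only if all its tangent spaces have dimension at most four (Theorem \ref{thmMain}).

The way in which we remove double points is best seen in an example.

\begin{ex}\label{exFold}
For a polynomial $u$ in one variable, consider the map $\A^2\to\A^4$ given by
\[(t_1,t_2)\mapsto\big(t_1,\ t_2^2,\ t_2^3-t_2,\ t_2\,u(t_1)\big).\]
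The first three coordinates identify the lines $t_2=1$ and $t_2=-1$, and nothing else. The last one takes values on these lines which differ by $2u$. Hence the double points correspond to the zeros of $u$, and they disappear when $u$ is replaced by a unit.
\end{ex}

For a general map $X\to\A^4$, we draw two copies of a curve $\Gamma$ on $X$, through the two preimages of a double point. By the extension theorem of Kaliman, Nori and Srinivas, an automorphism of $\A^4$ makes the first three coordinates identify these copies. The cylinder over their common image is the analogue of the disc in Whitney's argument \cite{Whitney}.

As in the topology of four-manifolds, dimension two is too low for general position to finish the work. The cylinder meets the rest of the surface, and the two curves cross themselves and each other. Both accidents produce triple points of the map to $\A^3$, at which the values of $u$ cannot be changed without affecting the other sheets. We deal with them by arithmetic. Triple points of the first kind are moved to places where a unit of $\Gamma$ is a primitive root modulo constants, so that $u$ agrees there with a unit. Those of the second kind depend only on the curves. They leave an obstruction of finite order, and we cancel it by using two curves for which the orders are coprime. The existence of the required primitive roots is a variant of the theorems of Bilharz \cite{Bilharz} and Lenstra \cite{Lenstra} on Artin's conjecture in function fields. The idea of using them to replace a residue by a unit comes from work on Euclidean algorithms \cite{CW,Lenstra}.

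\subsection*{Outline of the work}
Section \ref{secPrelim} collects the results that we quote and two elementary lemmas. In Section \ref{secNodal} we define nodal maps and pairings, which are the curves along which double points will move. In Section \ref{secStraight} we bring a nodal map into the form of Example \ref{exFold} along a pairing.

Section \ref{secTriple} is the core of the argument. There we control the points at which the function $u$ has to be preserved (Proposition \ref{propClean}). In Section \ref{secEmb} we perform the move and prove the embedding theorem. Section \ref{secFinal} discusses the limits of the method. The proofs of two technical statements, Lemmas \ref{lemPairing} and \ref{lemArtin}, are postponed to Section \ref{secAux}.

\begin{notation*}
We work over $k=\Fp$. The letter $X$ denotes an integral affine surface with finitely many singular points, and $A=k[X]$. We write $I(E)\subseteq A$ for the ideal of a closed subset $E$, and $V(\fm)$ for the zero set of an ideal $\fm$. Embeddings are closed. An \emph{immersion} is a morphism which is injective on Zariski tangent spaces, so that embeddings are the same as finite injective immersions.
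\end{notation*}

\section{Preliminaries}\label{secPrelim}

Besides the Bertini theorems \cite{Jouanolou}, class field theory and the Riemann hypothesis for curves \cite[Chapter 9]{Rosen}, and the Lang--Weil estimate \cite{LW}, we rely on the following two results.

\begin{thm}[Kaliman, Nori, Srinivas \cite{Kaliman,Srinivas}]\label{thmKNS}
Let $E$ be a reduced affine scheme of finite type over $k$, and let $TE$ be the total space of its Zariski tangent spaces. If $n>\max(2\dim E+1,\dim TE)$, then any two embeddings of $E$ in $\A^n$ differ by an automorphism of $\A^n$.
\end{thm}

We use this only for $n=4$, with $E$ the union of a nodal curve and a finite set. The next theorem is a special case of \cite[Theorem 2.4]{Das}, which rests on \cite{MMR,MM,KS}.

\begin{thm}\label{thmCI}
On an affine variety of dimension $d\geq2$ over $\Fp$, the ideal of any smooth point is generated by $d$ elements.
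\end{thm}

Given a power $q$ of $p$, we write $[n]=(q^n-1)/(q-1)$.

\begin{lem}\label{lemNumbers}
If $n$ is prime, then every prime factor of $[n]$ is at least $n$. If $n$ and $n'$ are different primes, then $[n]$ and $[n']$ are coprime.
\begin{proof}
Let $\ell$ be a prime factor of $[n]$. Either $q$ has order $n$ modulo $\ell$, so that $\ell>n$, or $q\equiv1$ and $[n]\equiv n$ modulo $\ell$, so that $\ell=n$. The second claim follows from $\gcd(q^n-1,q^{n'}-1)=q-1$.
\end{proof}
\end{lem}

\begin{definition}
A regular function on a smooth connected affine curve is \emph{indivisible} if it has a pole at every point at infinity and the orders of these poles have greatest common divisor $1$.
\end{definition}

An indivisible function has at least one zero.

\begin{lem}\label{lemInterp}
On a smooth connected affine curve with at least two points at infinity, any prescribed nonzero values on a finite set are taken by an indivisible function with simple zeros.
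\begin{proof}
Take a divisor at infinity whose coefficients are all large and have greatest common divisor $1$. Consider the affine space of functions with poles bounded by this divisor and with the prescribed values. By Riemann--Roch, a general member has exactly this polar divisor, and a double zero at a given point is a condition of codimension at least two.
\end{proof}
\end{lem}

\section{Nodal maps and pairings}\label{secNodal}

We introduce the class of maps within which all our modifications take place, and the curves used to modify them.

\begin{definition}
A finite immersion $f\colon X\to\A^4$ is \emph{nodal} if no fibre has more than two points, and every fibre $\{a,b\}$ with $a\neq b$ consists of smooth points and satisfies
\[df(T_aX)+df(T_bX)=k^4.\]
These fibres are the \emph{double points} of $f$. Two maps are \emph{equivalent} if they differ by an automorphism of $\A^4$.
\end{definition}

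A nodal map has finitely many double points, and it is an embedding if it has none.

\begin{lem}\label{lemNodal}
If all tangent spaces of $X$ have dimension at most four, then there is a nodal map $X\to\A^4$.
\begin{proof}
Embed $X$ in an affine space and take four general polynomials of degree at most three. Their leading forms have no common zero at the points at infinity of $X$, so they define a finite map. Polynomials of degree at most three take arbitrary values at three points and arbitrary $1$-jets at two points. Hence the map is an immersion at the finitely many singular points, and the following failures do not occur. Failing to be an immersion at a given smooth point has codimension $3>2$. Identifying a given point with a singular one has codimension $4>2$. Identifying two given smooth points non-transversally has codimension $5>4$. Identifying three given points has codimension $8>6$.
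\end{proof}
\end{lem}

\begin{definition}\label{defPairing}
A \emph{pairing} on $X$ consists of a smooth connected affine curve $\Gamma$, two finite immersions $\alpha,\beta\colon\Gamma\to X$ and a nonconstant unit $\eps\in k[\Gamma]$, satisfying the following:
\begin{enumerate}
\item The curve $C=\alpha(\Gamma)\cup\beta(\Gamma)$ lies in the smooth part of $X$, its only singularities are ordinary nodes, and its normalization is $\alpha\sqcup\beta\colon\Gamma\sqcup\Gamma\to C$.
\item The two preimages of a node of $C$ give two points $\gamma,\gamma'$ of $\Gamma$. All the points of $\Gamma$ obtained in this way, two for each node, are different. We write $N$ for the set they form.
\item For every node, the order of $\eps(\gamma)/\eps(\gamma')$ in $k^*$ is greater than $|N|$.
\end{enumerate}
\end{definition}

Since $\eps$ is nonconstant, $\Gamma$ has at least two points at infinity.

\begin{definition}
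Let $u\in k[\Gamma]$ have simple zeros, none of them in $N$. A nodal map is \emph{adapted to $(\Gamma,u)$} if its double points meeting $C$ are exactly the pairs $\{\alpha(z),\beta(z)\}$ with $u(z)=0$.
\end{definition}

The following lemma supplies all the pairings that we need. It is proved in Section \ref{secAux}.

\begin{lem}\label{lemPairing}
Let $a\neq b$ be smooth points of $X$, let $S\subseteq X\setminus\{a,b\}$ be finite and let $m$ be a positive integer. There exist a pairing with $C\cap S=\emptyset$, a point $o\in\Gamma\setminus N$ and a function $\rho\in k[\Gamma]$, such that
\begin{enumerate}
\item $\alpha(o)=a$ and $\beta(o)=b$,
\item $\rho$ has a simple zero at $o$ and no other zero,
\item the order of $\rho|_N$ in the group $(k^*)^N$ is prime to $m$.
\end{enumerate}
\end{lem}

\section{Straight maps}\label{secStraight}

Here we make the first three coordinates of a nodal map identify the two halves of a pairing, and we describe some automorphisms that preserve this position.

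\begin{notation*}
In this section and the next, $f$ is a nodal map adapted to $(\Gamma,u)$, and the zero set $Z$ of $u$ is not empty. We write $S$ for the union of the singular locus of $X$ and the double points of $f$ which do not meet $C$. It is a finite set disjoint from $C$.

By gluing every pair $\gamma,\gamma'$ in Definition \ref{defPairing} to a node, we obtain from $\Gamma$ a nodal affine curve $K$. We fix an embedding $K\subseteq\A^3$, which exists by general projection, and write $\iota\colon\Gamma\to K$ for the normalization. There is a finite immersion $C\to K$ whose composites with $\alpha$ and $\beta$ both equal $\iota$. Over a node of $K$ lie one node and two smooth points of $C$.
\end{notation*}

\begin{definition}
We say that $f=(\pi,s)\colon X\to\A^3\times\A^1$ is \emph{straight} if $\pi$ is finite, $\pi\circ\alpha=\pi\circ\beta=\iota$, the set $\pi(S)$ is disjoint from $K$, and $\alpha^*s-\beta^*s$ equals $u$ up to a unit of $k[\Gamma]$.
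\end{definition}

\begin{lem}\label{lemStraight}
The map $f$ is equivalent to a straight map.
\begin{proof}
Consider the functions $u_n=\eps^nu$, for $0\leq n\leq|N|$. By item (3) of Definition \ref{defPairing}, each of the $|N|/2$ nodes satisfies $u_n(\gamma)=\pm u_n(\gamma')$ for at most two values of $n$. Fix an $n$ for which no node does. There is a function $s_0$ on $C$ with $\alpha^*s_0-\beta^*s_0=u_n$: choose values with the two required differences at the three points over each node of $K$, and then choose $\beta^*s_0$ with the resulting values on $N$. By the choice of $n$, the three values over a node are different.

The map $C\to K\times\A^1$ with last coordinate $s_0$ is therefore a finite immersion which identifies only the pairs $\alpha(z),\beta(z)$ with $z\in Z$. Since the zeros of $u_n$ are simple, these pairs give ordinary nodes of the image. The map $f|_C$ has the same properties, so the two images are the same abstract curve. Send the points of $f(S)$ to different points outside $K\times\A^1$, and apply Theorem \ref{thmKNS} to $f(C\cup S)$. This gives everything except the finiteness of $\pi$.

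In suitable linear coordinates $y_1,y_2,y_3$, the image of $\pi$ satisfies an equation $F(y_1,y_2,y_3)=0$ which is monic in $y_1$. Then $(y_2,y_3)$ is finite on $C\cup S$, so some polynomial $G(y_2,y_3,s)$, monic of positive degree in $s$, vanishes on $C\cup S$. Replace $y_1$ by $y_1'=y_1+G$. Nothing changes on $C\cup S$, and the equation $F(y_1'-G,y_2,y_3)=0$ shows that $s$ is integral over $k[y_1',y_2,y_3]$. As $f$ is finite, so is the new $\pi$.
\end{proof}
\end{lem}

\subsection*{Tangency of the two sheets}
Consider the vector bundle $\cN=(\alpha^*TX\oplus\beta^*TX)/T\Gamma$ of rank three on $\Gamma$. A function $\varphi\in A$ with $\alpha^*\varphi=\beta^*\varphi$ defines a linear form on $\cN$, given by
\[\partial\varphi(\xi,\xi')=d\varphi(\xi)-d\varphi(\xi').\]
For a straight map with $\pi=(y_1,y_2,y_3)$, we set
\[w=\partial y_1\wedge\partial y_2\wedge\partial y_3,\]
a section of $\det\cN^\vee$. We have $w(\gamma)\neq0$ exactly when $\pi$ is an immersion at $\alpha(\gamma)$ and $\beta(\gamma)$ and the two image sheets are transverse. Since $f$ is nodal, this holds on $Z$. In particular $w$ has finitely many zeros.

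Let $x=(x_1,x_2)$ be two linear coordinates of $\pi$, and assume that $x$ is \'etale at one of the points $\alpha(\gamma),\beta(\gamma)$. Take $(\xi,\xi')$ with $dx(\xi)=dx(\xi')$, whose component at the other point is transverse to the corresponding branch of $C$. This vector spans the common kernel of $\partial x_1$ and $\partial x_2$ at $\gamma$. Hence
\begin{equation}
(\partial x_1\wedge\partial x_2\wedge\partial\varphi)(\gamma)=d\varphi(\xi)-d\varphi(\xi'),\tag{$\dagger$}\label{eqDet}
\end{equation}
up to a nonzero factor which does not depend on $\varphi$.

\subsection*{Shears}
By \emph{general coordinates} we mean linear coordinates $(x,y)=(x_1,x_2,y)$ on $\A^3$ for which the direction of the $y$-axis is a general point of $\PP^2$. We regard $x$ and $y$ as maps on $X$.

\begin{lem}\label{lemShear}
Let $f$ be straight and let $(x,y)$ be general coordinates. Let $P\subseteq X\setminus S$ be a nonempty finite set which meets no double point. After replacing $s$ by $s+\lambda y$, for a general $\lambda\in k$, the ideal
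\[\fc=\{h\in A\mid hA\subseteq k[x_1,x_2,s]\}\]
has no zero in $P$. For every $h$ in the ideal $\fa=\fc\cdot I(C\cup S)$, the map $(x,y+h,s)$ is straight and equivalent to $f$.
\begin{proof}
The map $x$ is finite, by Noether normalization. At smooth points $d\pi$ has rank at least one, because $f$ is an immersion. The rank is one only on a set of dimension at most one, because $w\neq0$. A general direction is not the image of any of these differentials, so $dx\neq0$ at all smooth points.

Let $c\in P$. For general $\lambda$, the function $s+\lambda y$ separates $c$ from the other points in its fibre under $x$, and its differential is injective on $\ker dx_c$. By Nakayama's lemma, $k[x_1,x_2,s+\lambda y]\to A$ is then surjective locally at the image of $c$. This proves the first claim. The second holds because $h$ is a polynomial in $x$ and $s$ which vanishes on $C\cup S$.
\end{proof}
\end{lem}

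From now on we fix a point $z\in Z$.

\begin{lem}\label{lemGeneral}
The map $f$ is equivalent to a straight map with the following properties:
\begin{enumerate}
\item For every $\gamma\in\Gamma$, the map $\pi$ is an immersion at $\alpha(\gamma)$ or at $\beta(\gamma)$.
\item $\pi^{-1}(\iota(z))=\{\alpha(z),\beta(z)\}$.
\item The composite of $\pi$ with the projection $\A^3\dashrightarrow\PP^2$ from $\iota(z)$ is generically \'etale.
\end{enumerate}
\begin{proof}
Assume that $f$ is straight and take general coordinates. Then $x$ is an immersion on $C$ and is \'etale at the points of $\alpha(Z)\cup\beta(Z)$. Moreover, the fibre of $x$ through $\alpha(z)$ meets $C\cup S$ only in $\alpha(z)$ and $\beta(z)$. Let $P_1$ be the rest of this fibre.

There are finitely many $\gamma$, none in $Z$, such that $x$ is \'etale neither at $\alpha(\gamma)$ nor at $\beta(\gamma)$. For each of them choose one of these two points which is a smooth point of $C$, and let $P_2$ be the set of chosen points. Finally, take $c_0\notin C\cup S$ at which $x$ is \'etale, with $x(c_0)\neq x(\alpha(z))$.

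Apply Lemma \ref{lemShear} to $P_1\cup P_2\cup\{c_0\}$. The ideal $\fa$ is trivial near $P_1\cup\{c_0\}$ and equals $I(C)$ near $P_2$, where $\ker dx$ is a line transverse to $C$. Hence there is $h\in\fa$ such that $y+h\neq y(\alpha(z))$ at all points of $P_1\cup\{c_0\}$, while $d(y+h)$ is nonzero on $\ker dx$ at the points of $P_2$ and is zero at $c_0$. The map $(x,y+h,s)$ satisfies (1) and (2). It satisfies (3) because the tangent plane to the sheet through $c_0$ does not contain $\iota(z)$.
\end{proof}
\end{lem}

\section{Triple points and tangencies}\label{secTriple}

We want to change the last coordinate of a straight map along $C$ without disturbing the other pairs identified by $\pi$. This is not possible where a third sheet crosses $K$, or where the two sheets along $K$ are tangent. In this section we choose where these points lie.

Given a straight map, let $D\subseteq X$ be the closure, with its reduced structure, of the set of points $c$ for which there is $c'\neq c$ such that $\pi(c)=\pi(c')$ and $\{c,c'\}$ is not of the form $\{\alpha(\gamma),\beta(\gamma)\}$.

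\begin{definition}\label{defClean}
Let $T\subseteq\Gamma$ be a finite set containing $N$. A straight map is \emph{clean outside $T$} if
\begin{enumerate}
\item $\pi$ is an immersion at all points of $C$,
\item for $\gamma\notin T$, we have $w(\gamma)\neq0$ and $\pi^{-1}(\iota(\gamma))=\{\alpha(\gamma),\beta(\gamma)\}$,
\item the scheme $C\cap D$ is reduced and contained in $\alpha(T)\cup\beta(T)$.
\end{enumerate}
\end{definition}

The arithmetic input is the following lemma, also proved in Section \ref{secAux}.

\begin{lem}\label{lemArtin}
Let $\Theta$ be a smooth connected affine curve, with smooth completion $\overline\Theta$. Let $v$ be a nonzero element of an invertible $k[\Theta]$-module $L$, let $\fm\subseteq k[\Theta]$ be a nonzero ideal and let $\eps$ be a nonconstant unit. Let $u\in k[\Theta]$ be a nonzero function whose orders at the points of $\overline\Theta\setminus V(\fm)$ have greatest common divisor $1$. Assume that these data are defined over $\F_q$, and that the points at infinity and the zeros of $\fm$ and of $u$ are $\F_q$-rational.

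Then, for every sufficiently large prime $n$, there is $v'\in v+\fm L$ with the following properties:
\begin{enumerate}
\item The zeros of $v'$ outside $V(\fm)$ are simple, and they are the conjugates over $\F_q$ of a single point $t\in\Theta(\F_{q^n})$.
\item $\eps(t)\notin\F_q$, and $u(t)=\eps(t)^{(q-1)e}$ for some integer $e$.
\end{enumerate}
\end{lem}

\begin{prop}\label{propClean}
Let $F\subseteq\Gamma\setminus N$ be finite. The map $f$ is equivalent to a straight map which is clean outside a set $T$ disjoint from $F$. If $u$ is indivisible and $u=1$ on $N$, then we may also arrange that $u$ agrees on $T$ with a unit of $k[\Gamma]$.
\begin{proof}
We start from a map as in Lemma \ref{lemGeneral}.

\smallskip
\emph{Step 1: the other sheets.} Choose new general coordinates $(x,y)$ and set $B=x(C)$. The following hold:
\begin{enumerate}
\item[(a)] The map $x$ is an immersion on $C$. For every zero $\gamma$ of $w$, it is \'etale at one of the points $\alpha(\gamma),\beta(\gamma)$, and the other point is a smooth point of $C$.
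\item[(b)] $B\cap x(S)=\emptyset$, and $x\circ\alpha\colon\Gamma\to B$ is an isomorphism over a neighbourhood of $x(\alpha(z))$.
\item[(c)] The map $x$ is \'etale at all points over $x(\alpha(z))$.
\end{enumerate}
Indeed, each condition excludes a set of directions of dimension at most one. For (a), use item (1) of Lemma \ref{lemGeneral} if $\gamma\notin N$; if $\gamma\in N$, observe that a map which is an immersion on $C$ is \'etale at its nodes. For (c), use items (2) and (3): apart from $\alpha(z)$ and $\beta(z)$, the points in question form a general fibre of the projection from $\iota(z)$.

Outside $x(S)$, the map $x$ is a finite map of smooth surfaces and hence flat. Therefore $W=\Gamma\times_{\A^2}X$ is finite and flat over $\Gamma$, and it is \'etale over $z$. Two of its components are the graphs of $\alpha$ and $\beta$. Let $\Theta_1,\dots,\Theta_r$ be the normalizations of the others, with their finite projections
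\[\gamma_j\colon\Theta_j\to\Gamma,\qquad c_j\colon\Theta_j\to X.\]
The curves $R_j=c_j(\Theta_j)$ miss $S$. By (b) and (c), near the fibre over $z$ the curve $W$ is smooth and maps isomorphically to $x^{-1}(B)$. Thus, at the points over $z$, the map $\Theta_j\to R_j$ is a local isomorphism and $R_j$ meets neither $C$ nor any other $R_i$. Set
\[v_j=c_j^*y-\gamma_j^*\alpha^*y\in k[\Theta_j].\]
The fibre $\pi^{-1}(\iota(\gamma))$ consists of $\alpha(\gamma)$, $\beta(\gamma)$ and the points $c_j(\theta)$ with $\gamma_j(\theta)=\gamma$ and $v_j(\theta)=0$. By item (2) of Lemma \ref{lemGeneral}, $v_j$ has no zero over $z$.

To treat tangencies at the same time, write $\Theta_0=\Gamma$, $\gamma_0=\mathrm{id}$ and $v_0=w$. Let $L_0$ be the module of sections of $\det\cN^\vee$, and let $L_j=k[\Theta_j]$ for $j\geq1$.

\smallskip
\emph{Step 2: the effect of shears.} Apply Lemma \ref{lemShear} to a set $P$ containing the following points: $\alpha(\gamma)$ and $\beta(\gamma)$ for all zeros $\gamma$ of $w$; the points $c_j(\theta)$ with $\theta$ over $z$; and the points $c_j(\theta)\notin C$ with $v_j(\theta)=0$. None of them lies in $S$ or in a double point. Replacing $y$ by $y+h$, for $h\in\fa$, adds
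\[\Lambda(h)=(\partial x_1\wedge\partial x_2\wedge\partial h,\ c_1^*h,\dots,c_r^*h)\]
to $(v_0,\dots,v_r)$. We claim that there are nonzero ideals $\fm_j\subseteq k[\Theta_j]$ with
\begin{equation}
\fm_0L_0\oplus\dots\oplus\fm_rL_r\subseteq\Lambda(\fa),\tag{$\ddagger$}\label{eqImage}
\end{equation}
such that $\fm_j$ has no zero over $z$ for $j\geq1$.

For $j\geq1$, only the $j$th component of $\Lambda$ is nonzero on the ideal $\fa\, I(C)\prod_{i\neq j}I(R_i)$. This ideal has no zero among the points $c_j(\theta)$ with $\theta$ over $z$. The product of its image in $k[R_j]$ with the conductor of $k[R_j]\subseteq k[\Theta_j]$ is a suitable $\fm_j$. For $j=0$, consider the ideal $\fa\, I(\beta(\Gamma))\prod_iI(R_i)$. On it only the component in $L_0$ is nonzero, and this component is $A$-linear through $\alpha^*$. It does not vanish identically, by \eqref{eqDet} at a general point of $\Gamma$. As $\alpha$ is finite and birational onto its image, the image of this ideal contains some $\fm_0L_0$. The claim follows. The ideals $\fm_j$ are not affected by later replacements of $y$.

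After one such replacement, we may assume the following:
\begin{enumerate}
\item[(d)] All $v_j$ are nonzero, $w$ has no zero in $V(\fm_0)$, and for $j\geq1$ every zero $\theta\in V(\fm_j)$ of $v_j$ satisfies $c_j(\theta)\in C$.
\end{enumerate}
Indeed, it is enough that finitely many affine functions of $h\in\fa$ take nonzero values, so we only have to check that none of them vanishes identically. One which vanishes at $h=0$ involves only points of $P$, near which $\fa=I(C)$. The value $h(c_j(\theta))$ is then arbitrary if $c_j(\theta)\notin C$. The value of $\partial x_1\wedge\partial x_2\wedge\partial h$ at a zero of $w$ is arbitrary by (a) and \eqref{eqDet}.

\smallskip
\emph{Step 3: the choice of $T$.} We apply Lemma \ref{lemArtin} to each $(\Theta_j,L_j,v_j,\fm_j)$, with the unit $\gamma_j^*\eps$ and the function $\gamma_j^*u$. For $j\geq1$, this function has a simple zero over $z$, which lies outside $V(\fm_j)$, so the hypothesis on its orders holds. For $j=0$ it holds if $u$ is indivisible; if not, we use any indivisible function in place of $u$ on $\Theta_0$.

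Choose $\F_q$ as required by the lemma for all $j$, and so that the maps $\gamma_j$ are defined over $\F_q$. We also require the following finitely many points of $\Gamma$ to be $\F_q$-rational: those of $F\cup N$, those over which $W\to\Gamma$ is not \'etale, and those over singular points of $B$. Take different large primes $n_0,\dots,n_r$, and let $v_j'$, $t_j$ and $e_j$ be given by the lemma. By \eqref{eqImage}, one more replacement of $y$ turns every $v_j$ into $v_j'$. Condition (d) is preserved.

Let $T_j$ be the set of conjugates of $\gamma_j(t_j)$. Since the value of $\eps$ at this point is not in $\F_q$, the set $T_j$ consists of $n_j$ points of degree $n_j$, and the conjugates of $t_j$ map bijectively onto it. So the union
\[T=N\cup T_0\cup\dots\cup T_r\]
is disjoint, and it misses $F$.

Assume that $u$ is indivisible and equals $1$ on $N$. By Lemma \ref{lemNumbers}, there is an integer $e$ with $e\equiv e_j$ modulo $[n_j]$ for all $j$. The unit $\eps^{(q-1)e}$ agrees with $u$ on every $T_j$. It equals $1$ on $N$, because the points of $N$ are $\F_q$-rational.

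\smallskip
\emph{Step 4: cleanness.} We describe $\pi$ over the formal neighbourhood of each point $\iota(\gamma)$. In every case below, $\pi$ is an immersion at all points of the fibre. Hence the germ of $D$ at such a point lies in the intersections of its sheet with the other sheets, once the branches given by the pairs $\{\alpha(\cdot),\beta(\cdot)\}$ have been removed.

If $\gamma\notin T$, then (d) shows that $w(\gamma)\neq0$ and that the fibre is contained in $C$. There are two transverse sheets, meeting along $K$ only. So $\alpha(\gamma)$ and $\beta(\gamma)$ are not in $D$.

If $\gamma\in N$, then (d) shows that the fibre consists of the three points of $C$, and that $w(\gamma)$ and $w(\gamma')$ are nonzero. Let $\tau,\tau'$ be the tangent lines of the branches of $K$. The sheet through the node of $C$ has tangent plane $\tau+\tau'$. The other two sheets meet it transversally, one along each branch of $K$. So the node is not in $D$. These two sheets meet each other transversally, in a direction different from $\tau$ and $\tau'$.

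If $\gamma\in T\setminus N$, then $x$ is \'etale at all points over $x(\alpha(\gamma))$, and $B$ is smooth there, with local equation $b$. The sheets are graphs of formal functions of $x$. Write $y_\alpha$ and $y_\beta$ for those through $\alpha(\gamma)$ and $\beta(\gamma)$, and write $y_\alpha-y_\beta=b\varphi$. By \eqref{eqDet}, $w$ equals $\varphi|_B$ up to a unit. If $\gamma\in T_0$, there is no other sheet and $\varphi|_B$ has a simple zero, so $\{\varphi=0\}$ is smooth and transverse to $B$. If $\gamma\in T_j$ with $j\geq1$, then $\varphi$ is a unit and there is exactly one more sheet, the graph of a function $y_c$. Both $y_c-y_\alpha$ and $y_c-y_\beta$ restrict to $v_j$ on $B$. This has a simple zero, so they define smooth curves transverse to $B$.

Thus the points of $C\cap D$ are smooth points of $C$ lying over $T$, and at each of them $D$ is contained in a smooth formal curve transverse to $C$. All the conditions of Definition \ref{defClean} follow.
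\end{proof}
\end{prop}

\section{Embeddings in four-space}\label{secEmb}

We can now change the function $u$ as in Example \ref{exFold}. Repeating this operation along two pairings will remove a double point.

\begin{prop}\label{propMove}
Let $f$ be a nodal map adapted to $(\Gamma,u)$, where $u$ has at least one zero, and let $F\subseteq\Gamma\setminus N$ be finite.
\begin{enumerate}
\item There is a finite set $T\supseteq N$, disjoint from $F$ and from the zeros of $u$, with the following property. For every $u'\in k[\Gamma]$ with simple zeros and with $u'=u$ on $T$, there is a nodal map adapted to $(\Gamma,u')$ which has the same double points as $f$ away from $C$.
\item If $u$ is indivisible and $u=1$ on $N$, then there is a nodal map whose double points are exactly those of $f$ which do not meet $C$.
\end{enumerate}
\begin{proof}
Add the zeros of $u$ to $F$ and apply Proposition \ref{propClean}. We prove (1) for the resulting $T$; then (2) follows by taking $u'$ to be a unit. We may assume that $f=(\pi,s)$ is straight and clean outside $T$. Multiplying $u$ and $u'$ by the same unit, we may also assume that $u=\alpha^*s-\beta^*s$.

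Since $u'-u$ vanishes on $N$, there is a regular function $h_0$ on $C$ with $\alpha^*h_0=u'-u$ and $\beta^*h_0=0$. It vanishes on $\alpha(T)\cup\beta(T)$, and hence on the scheme $C\cap D$. Let $\Sigma$ be the union of $S$ and the set of points where $\pi$ is not an immersion. It is closed and disjoint from $C$. Therefore $h_0$ extends to a function
\[h\in I(D)\cap I(\Sigma)^2.\]
Set $f'=(\pi,s+h)$. This map is finite because $\pi$ is. It is an immersion because $dh=0$ at the points of $\Sigma$.

Let $c\neq c'$ satisfy $\pi(c)=\pi(c')$. If $\{c,c'\}$ is not of the form $\{\alpha(\gamma),\beta(\gamma)\}$, then $h(c)=h(c')=0$, so $f'$ identifies these points exactly when $f$ does. This gives the double points of $f$ which do not meet $C$. They remain transverse, since they lie in $\Sigma$, and their images under $\pi$ are outside $K$.

A pair $\{\alpha(\gamma),\beta(\gamma)\}$ is identified by $f'$ exactly when $u'(\gamma)=0$. In that case $\gamma\notin T$, so the fibre has no third point and the sum of the two tangent planes projects onto $k^3$. The sum also contains the direction of the last coordinate, because the zero of $u'$ is simple. Hence the two planes are transverse.
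\end{proof}
\end{prop}

\begin{prop}\label{propRemove}
Let $\{a,b\}$ be a double point of a nodal map $f$. There is a nodal map whose double points are exactly the other double points of $f$.
\begin{proof}
Let $\mathcal D$ be the set of the other double points. By Lemma \ref{lemPairing}, there are a pairing $\Gamma_1$ whose curve $C_1$ misses the members of $\mathcal D$, a point $o_1$ over $(a,b)$, and a function $\rho_1$ vanishing only at $o_1$, to order one. Let $m_1$ be the order of $\rho_1|_{N_1}$. Apply the lemma again with $m=m_1$, now also avoiding one point on each component of $C_1$. We obtain $\Gamma_2,o_2,\rho_2$ such that $C_1\cap C_2$ is finite and the order $m_2$ of $\rho_2|_{N_2}$ is prime to $m_1$.

Let $F_j\subseteq\Gamma_j$ be the finite set of points sent into $C_1\cap C_2$ by $\alpha_j$ or by $\beta_j$. It contains $o_j$. Call a function on $\Gamma_j$ \emph{good} if it is indivisible and has simple zeros, none of them in $F_j\cup N_j$. By Lemma \ref{lemInterp}, good functions take arbitrary nonzero values on any finite set.

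Let each of $u_1,u_2$ be good or equal to $1$. We say that a nodal map has \emph{type} $(u_1,u_2)$ if its double points are the members of $\mathcal D$ and the pairs given by the zeros of $u_1$ and $u_2$. It has type $(u_1,u_2)^+$ if it has, in addition, the double point $\{a,b\}$. For both values of $j$, a map of the first type is adapted to $(\Gamma_j,u_j)$, and a map of the second type is adapted to $(\Gamma_j,\rho_ju_j)$. Item (1) of Proposition \ref{propMove}, with $F=\{o_j\}$, gives two operations:
\begin{enumerate}
\item[(i)] From type $(u_1,u_2)^+$ we can remove $\{a,b\}$, while replacing $u_j$ by a good function which equals $\rho_ju_j$ on $N_j$.
\item[(ii)] From type $(u_1,u_2)$, with $u_1$ good, we can restore $\{a,b\}$, while replacing $u_1$ by a good function which equals $u_1/\rho_1$ on $N_1$.
\end{enumerate}
For (i), take a good $u'$ which equals $\rho_ju_j$ on $T$. For (ii), take $u'=\rho_1u_1'$, where $u_1'$ is good and equals $u_1/\rho_1$ on $T$.

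Choose a positive integer $M$ with $M\equiv1$ modulo $m_1$ and $M\equiv0$ modulo $m_2$. The map $f$ has type $(1,1)^+$. Apply (i) with $j=1$. Then repeat $M$ times the operation (ii) followed by (i) with $j=2$. We reach a type $(u_1,u_2)$ in which both functions are good and
\[u_1|_{N_1}=\rho_1^{\,1-M}|_{N_1}=1,\qquad u_2|_{N_2}=\rho_2^{\,M}|_{N_2}=1.\]
Item (2) of Proposition \ref{propMove}, applied first to $\Gamma_1$ and then to $\Gamma_2$, leaves only the double points in $\mathcal D$.
\end{proof}
\end{prop}

\begin{thm}\label{thmMain}
An integral affine surface over $\Fp$ with isolated singularities embeds in $\A^4$ if and only if all its tangent spaces have dimension at most four. In particular, every smooth connected affine surface over $\Fp$ embeds in $\A^4$.
\begin{proof}
The condition is clearly necessary. If it holds, start with the nodal map of Lemma \ref{lemNodal} and remove its double points one at a time by Proposition \ref{propRemove}.
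\end{proof}
\end{thm}

\begin{ex}
The theorem applies to the product of any two smooth connected affine curves, and to the complement of any curve in $\PP^2$. The complement of a smooth conic has Picard group of order two, generated by the canonical class. Smooth hypersurfaces in $\A^3$ have trivial canonical class, so the number four cannot be lowered.
\end{ex}

\begin{cor}
A smooth connected affine surface over $\Fp$ is isomorphic to a complete intersection of two hypersurfaces in $\A^4$ if and only if its canonical bundle is trivial.
\begin{proof}
Necessity is the adjunction formula. Conversely, embed the surface in $\A^4$. If the canonical bundle is trivial, Serre's construction presents the ideal of the surface as a quotient of a projective module of rank two. This module is free, by the Quillen--Suslin theorem.
\end{proof}
\end{cor}

\section{Final Remarks}\label{secFinal}

\subsection*{Other fields}
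The choice of ground field matters in three places. Theorem \ref{thmCI} makes a double point principal on a curve. The fact that $k^*$ is a torsion group gives the finite orders used in Proposition \ref{propRemove}. Counting points over finite fields gives Lemmas \ref{lemPairing} and \ref{lemArtin}. Only the first has an evident replacement over other fields, namely the vanishing of the Segre class. We do not know whether this vanishing suffices for a smooth affine surface over $\C$ or $\overline{\mathbb Q}$ to embed in $\A^4$. Over $\C$, zero-cycles also obstruct the uniqueness of embeddings in $\A^{2d+1}$, as Fedorov has recently shown \cite{Fedorov}.

\subsection*{Degrees}
The proof gives no bound for the degree of the embedding, and some lack of uniformity is unavoidable. Spread out a complex surface from \cite{BMS} to a family of smooth connected surfaces over a finitely generated subring of $\C$. By Theorem \ref{thmMain}, the geometric fibre over every closed point embeds in $\A^4$. The degrees of these embeddings and of their inverses cannot all be bounded. If they were, Chevalley's constructibility theorem would give an embedding of the complex surface.

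\section{Auxiliary results}\label{secAux}

It remains to prove Lemmas \ref{lemArtin} and \ref{lemPairing}. Neither proof uses the results of Sections \ref{secStraight}--\ref{secEmb}.

\subsection*{Primitive roots}
The first proof is the usual sieve with character sums.

\begin{proof}[Proof of Lemma \ref{lemArtin}]
We work over $\F_q$. Let $G$ be the group of divisors on $\Theta\setminus V(\fm)$, modulo the divisors of the rational functions $\varphi$ which are congruent to $1$ modulo $\fm$ at the points of $V(\fm)$. This is a ray class group of $\overline\Theta$ divided by the classes of the points at infinity, so it is finite. Let $\kappa\in G$ be the class of the part of $\dv v$ outside $V(\fm)$.

Fix a point $\infty$ at infinity with $\ord_\infty\eps\neq0$. Let $n$ be a prime greater than $q$, $|\ord_\infty\eps|$ and $16$, and set $Q=q^n$. By Lemma \ref{lemNumbers}, the order $[n]$ of the cyclic group $E=\F_Q^*/\F_q^*$ is prime to $q-1$ and to $\ord_\infty\eps$. Let $U$ be the complement in $\Theta$ of the zeros of $\fm$ and of $u$. For $t\in U(\F_Q)$, let $\langle t\rangle\in G$ be the class of the sum of the $n$ translates of $t$ by $\mathrm{Gal}(\F_Q/\F_q)$. Write $\Nm$ for the norm of $\F_Q/\F_q$. We look for $t$ such that
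\begin{equation}
\langle t\rangle=\kappa,\qquad \Nm u(t)=1,\qquad \eps(t)\text{ generates }E.\tag{$*$}\label{eqWanted}
\end{equation}
This is enough. The last condition implies that $\eps(t)\notin\F_q$, so $t$ has $n$ different conjugates. It also implies that $\eps(t)^{q-1}$ generates the group of elements of norm one, which contains $u(t)$. The first condition provides a function $\varphi$ as above for which $v'=\varphi v$ has the required zeros, and $v'$ lies in $v+\fm L$.

Given characters $\omega$, $\chi$ and $\psi$ of $G$, $\F_q^*$ and $E$, set
\[S(\omega,\chi,\psi)=\sum_{t\in U(\F_Q)}\omega(\langle t\rangle)\,\chi(\Nm u(t))\,\psi(\eps(t)).\]
By class field theory and Kummer theory, this is the sum of the Frobenius values of a character of the fundamental group of $U_{\F_Q}$. The factor coming from $\omega$ is unramified on $\overline\Theta\setminus V(\fm)$, and the other two are tame. So the conductor is bounded independently of $n$.

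We claim that this character is geometrically nontrivial unless $\omega$, $\chi$ and $\psi$ are all trivial. If $\psi\neq1$, it is ramified at $\infty$, because the order of $\psi$ is prime to $\ord_\infty\eps$ and to the order of $\chi$. If $\psi=1$ and $\chi\neq1$, it is ramified at any point outside $V(\fm)$ where the order of $u$ is not a multiple of the order of $\chi$; such a point exists by hypothesis. Finally, a geometrically trivial $\omega$ depends only on the degree of a divisor. It is trivial on the rational point $\infty$, and so it is trivial.

By the Riemann hypothesis for curves, there is thus a constant $c$, independent of $n$, such that $S(1,1,1)\geq Q-c\sqrt Q$ and all the other sums have absolute value at most $c\sqrt Q$. The number of solutions of \eqref{eqWanted} is a positive multiple of
\[\sum_{\omega,\chi}\ \sum_{d\mid[n]}\frac{\mu(d)}{\phi(d)}\sum_{\psi\text{ of order }d}\omega(\kappa)^{-1}S(\omega,\chi,\psi),\]
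where $\mu$ and $\phi$ are the functions of M\"obius and Euler. If $[n]$ has $l$ different prime factors, this is at least $Q-|G|(q-1)2^lc\sqrt Q$. Lemma \ref{lemNumbers} gives $16^l\leq Q$, that is, $2^l\leq Q^{1/4}$. Hence there are solutions for all large primes $n$.
\end{proof}

\subsection*{A family of pairings}
Let $a$, $b$ and $S$ be as in Lemma \ref{lemPairing}, and set $o=(a,b)$. Embed $X$ in $\A^d$. Let $Y\subseteq X\times X\subseteq\A^{2d}$ be the reduced zero set of two general polynomials of degree at most two which vanish at $o$. Write $\alpha,\beta\colon Y\to X$ for the projections. Such polynomials have arbitrary differentials at $o$ and arbitrary $1$-jets at any other point. The Bertini theorems and a count of dimensions give the following:
\begin{itemize}
\item $Y$ is an irreducible surface. It meets the diagonal and the singular locus of $X\times X$ in finite sets, and it contains none of the points $(a,a)$, $(b,b)$, $(b,a)$.
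\item At smooth points of $X\times X$, the surface $Y$ is smooth and $d\alpha$ and $d\beta$ are nonzero.
\item The points of $Y$ having $a$ or $b$ as a coordinate are smooth points of $X\times X$, and both $\alpha$ and $\beta$ are \'etale at them.
\end{itemize}
Moreover, $\alpha$ and $\beta$ are finite. Indeed, the centre of each linear projection $\A^{2d}\to\A^d$ meets the projective closure of $X\times X$ in dimension at most one, and the two leading forms have no common zero there.

Let $P\subseteq Y\times Y$ be the set of pairs $(y,y')$ with $y\neq y'$ such that $\{\alpha(y),\beta(y)\}$ meets $\{\alpha(y'),\beta(y')\}$. Its closure $\overline P$ is finite over each factor. Let $O$ be the finite set of points $o'$ with $(o,o')\in P$. By the properties above, $(o,o)\notin\overline P$. Each point $(o,o')$ lies on just one of the four fibre products $Y\times_XY$, so $P$ is \'etale over $X$ there.

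By Theorem \ref{thmCI}, the ideal of $o$ in $k[Y]$ has two generators $h_0,\rho_0$. Adding a constant multiple of $h_0$ to $\rho_0$, we may assume that $\rho_0$ has no zero in $O$. The function $\eps=1+h_0+\rho_0h_1$ takes arbitrary values on any finite set where $\rho_0\neq0$, as $h_1$ varies in $k[Y]$. Every two-dimensional component of $P$ dominates both factors. Hence we can choose $h_1$ so that $\eps$ is nonconstant, has no zero in $O$, and $\eps(y)/\eps(y')$ is nonconstant on each of these components. Set $\rho=\rho_0\eps$. Then $\eps-1$ and $\rho$ generate the ideal of $o$.

Let $V$ be the space of polynomials of degree at most three on $\A^{2d}$. For $g\in V$, define
\[\Gamma_g=\{\eps-1+\rho g=0\}\subseteq Y.\]
On $\Gamma_g$ the function $\rho$ generates the ideal of $o$, so $\Gamma_g$ is smooth at $o$. The function $\eps$ is a unit on $\Gamma_g$, with inverse $1+\rho_0g$.

\begin{lem}\label{lemFamily}
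For general $g$, the data $(\Gamma_g,\alpha,\beta,\eps)$ form a pairing with $C\cap S=\emptyset$ and $o\notin N$. The set $N$ consists of the first coordinates of the points of $P\cap(\Gamma_g\times\Gamma_g)$.
\begin{proof}
On $Y^\circ=\{\rho\neq0\}$, the curve $\Gamma_g$ is given by $g=(1-\eps)/\rho$. It is a general hyperplane section for an embedding of $Y^\circ$, and it avoids any given finite set not containing $o$. Hence $\Gamma_g$ is smooth and irreducible. It misses $O$ and the diagonal, and its projections miss $S$ and the singular points of $X$. Two general points of $Y$ lie on a general $\Gamma_g$, so $\eps$ is not constant on it.

The members of $V$ take arbitrary values at three points and arbitrary $1$-jets at two points. The projection $\alpha$ fails to be \'etale on a set of dimension at most one, and passing through such a point in the direction of $\ker d\alpha$ imposes two conditions. So $\alpha$, and likewise $\beta$, is an immersion on $\Gamma_g$.

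Passing through both points of a pair in $Y^\circ$ imposes two conditions. So $P\cap(\Gamma_g\times\Gamma_g)$ is finite, of bounded cardinality, and it avoids any given subset of $P$ of dimension at most one. We use this to avoid the pairs at which a projection is not \'etale, and those at which the order of $\eps(y)/\eps(y')$ does not exceed the bound on the cardinality. We also avoid the pairs in which $y'$ is the transpose of $y$; these form a set of dimension at most one, because $(b,a)\notin Y$. Each remaining pair gives one crossing of two branches of $C$. Their tangency is a third condition, so it does not occur. Finally, the triples of different points with $(y,y'),(y,y'')\in P$ form a set of dimension at most two and impose three conditions, so none lies on $\Gamma_g$. This verifies Definition \ref{defPairing}.
\end{proof}
\end{lem}

Let $J\subseteq V\times P$ be the subscheme defined by the two equations $y,y'\in\Gamma_g$. Let $V^\circ\subseteq V$ be a dense affine open set on which Lemma \ref{lemFamily} holds and over which $J$ is finite. Choose a finite normal extension $\mathcal K$ of $k(V)$ over which all the geometric points $(y_i,y_i')$, $1\leq i\leq l$, of the generic fibre of $J\to V$ are rational. Let $\widetilde V$ be the normalization of $V^\circ$ in $\mathcal K$. After shrinking $V^\circ$, the $y_i$ are morphisms $\widetilde V\to Y^\circ$, and their values at any point over $g$ form the set $N$ of $\Gamma_g$. The functions $r_i=\rho(y_i)$ are units on $\widetilde V$.

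\begin{lem}\label{lemIndependent}
The units $r_1,\dots,r_l$ are multiplicatively independent modulo $k^*$.
\begin{proof}
For each $i$ we find a valuation of $\mathcal K$ over $k$ which is positive on $r_i$ and zero on the other $r_j$.

Over $P\cap(Y^\circ\times Y^\circ)$, the scheme $J$ is a bundle of affine spaces of dimension $\dim V-2$. Hence $(y_i,y_i')$ lies over the generic point of a two-dimensional component $P_0$ of $P$, and just one component $J_0$ of $J$ dominates $P_0$. The closure of $P_0$ is finite over $Y$, so $P_0$ contains a point $(o,o')$ with $o'\in O$. Consider the affine hyperplane
\[H=\{g\in V\mid o'\in\Gamma_g\}.\]
For general $g\in H$, the curve $\Gamma_g$ contains no other point of $O$, and its branches through $o$ and $o'$ have transverse images in $X$. The latter means that $J\to V$ is \'etale at $(g,o,o')$. The component of $J$ through this point then dominates $V$ and lies over $P_0$, so it is $J_0$.

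Let $\nu$ be a valuation of $\mathcal K$ extending the order of vanishing along $H$, and let $\cO$ be its ring. We claim that all $y_j$ and $y_j'$ have coordinates in $\cO$. If this fails for some $j$, it fails for both points, since $\overline P$ is finite over each factor. Choose coordinate functions $\xi,\xi'$ on $\A^{2d}$ with $\xi(y_j),\xi'(y_j')\notin\cO$. The polynomial
\[\delta=\Big(1-\frac{\xi}{\xi(y_j)}\Big)\Big(1-\frac{\xi'}{\xi'(y_j')}\Big)\]
has coefficients in $\cO$, vanishes at $y_j$ and $y_j'$, and reduces to $1$. Let $g\in V(\cO)$ be the tautological point. For $\lambda\in k$, the triple $(g+\lambda\delta,y_j,y_j')$ is a $\mathcal K$-point of $J$, and $g+\lambda\delta$ reduces to the generic point of $H+\lambda$. The hyperplanes $H+\lambda$ are all different, so almost all of them meet $V^\circ$. For such a $\lambda$, our $\mathcal K$-point lies over an $\cO$-point of $V^\circ$. Since $J$ is finite over $V^\circ$, it has coordinates in $\cO$. This contradiction proves the claim.

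Each pair $(y_j,y_j')$ therefore reduces to a point of $\overline P$ whose two coordinates lie on the curve of the generic point of $H$. So $\nu(r_j)\geq0$, with strict inequality exactly when the reduction is $(o,o')$. By Hensel's lemma at the \'etale point found above, this happens for exactly one $j$, and that point of the generic fibre lies on $J_0$. The automorphisms of $\mathcal K$ over $k(V)$ act transitively on the points of the generic fibre of $J_0$. Replacing $\nu$ by a conjugate, we obtain $j=i$.
\end{proof}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemPairing}]
By Lemma \ref{lemFamily}, it suffices to find a point of $\widetilde V$ at which all the $r_i$ have order prime to $m$.

The group $k[\widetilde V]^*/k^*$ is free of finite rank. Choose units $\tau_1,\dots,\tau_l$ forming a basis of the saturation of the subgroup generated by the $r_i$. Then $r_i=a_i\prod_j\tau_j^{\,n_{ij}}$, with $a_i\in k^*$, and the matrix $(n_{ij})$ is nonsingular by Lemma \ref{lemIndependent}. As $k^*$ is divisible, we may rescale the $\tau_j$ so that all $a_i=1$.

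Let $\widetilde V$ and the $\tau_j$ be defined over $\F_q$. Since $\widetilde V$ is normal, a root in $\mathcal K$ of a unit is again a unit. So the $\tau_j$ are independent in $\mathcal K^*/(\mathcal K^*)^\ell$ for every prime $\ell$. By Kummer theory, the cover of $\widetilde V$ given by
\[\zeta_j^{\,q-1}=\tau_j,\qquad 1\leq j\leq l,\]
is geometrically irreducible. By the Lang--Weil estimate, it has an $\F_{q^n}$-point for every large $n$. Take $n>m$ prime. At the image of this point, every $r_i$ is a $(q-1)$th power in $\F_{q^n}^*$, so its order divides $[n]$. This is prime to $m$, by Lemma \ref{lemNumbers}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bilharz}
H.~Bilharz.
\newblock Primdivisoren mit vorgegebener Primitivwurzel.
\newblock {\em Math. Ann.}, 114:476--492, 1937.

\bibitem{BMS}
S.~Bloch, M.~P. Murthy, and L.~Szpiro.
\newblock Zero cycles and the number of generators of an ideal.
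\newblock {\em M\'em. Soc. Math. France (N.S.)}, 38:51--74, 1989.

\bibitem{CW}
G.~Cooke and P.~J. Weinberger.
\newblock On the construction of division chains in algebraic number rings, with applications to $SL_2$.
\newblock {\em Comm. Algebra}, 3:481--524, 1975.

\bibitem{Das}
M.~K. Das.
\newblock On two conjectures of Murthy.
\newblock arXiv:1710.04281, 2017.

\bibitem{Fedorov}
T.~Fedorov.
\newblock Zero-cycles and inequivalent embeddings of smooth affine varieties into affine space.
\newblock arXiv:2612.48752.

\bibitem{FvS}
P.~Feller and I.~van Santen.
\newblock Existence of embeddings of smooth varieties into linear algebraic groups.
\newblock {\em J. Algebraic Geom.}, 32:729--786, 2023.

\bibitem{Forster}
O.~Forster.
\newblock Plongements des vari\'et\'es de Stein.
\newblock {\em Comment. Math. Helv.}, 45:170--184, 1970.

\bibitem{Holme}
A.~Holme.
\newblock Embedding-obstruction for singular algebraic varieties in $\PP^N$.
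\newblock {\em Acta Math.}, 135:155--185, 1975.

\bibitem{Jouanolou}
J.-P. Jouanolou.
\newblock {\em Th\'eor\`emes de Bertini et applications}.
\newblock Birkh\"auser, 1983.

\bibitem{Kaliman}
S.~Kaliman.
\newblock Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$.
\newblock {\em Proc. Amer. Math. Soc.}, 113:325--334, 1991.

\bibitem{KS}
A.~Krishna and V.~Srinivas.
\newblock Zero cycles on singular varieties.
\newblock In {\em Algebraic Cycles and Motives, Vol. 1}, pages 264--277. Cambridge University Press, 2007.

\bibitem{LW}
S.~Lang and A.~Weil.
\newblock Number of points of varieties in finite fields.
\newblock {\em Amer. J. Math.}, 76:819--827, 1954.

\bibitem{Lenstra}
H.~W. Lenstra, Jr.
\newblock On Artin's conjecture and Euclid's algorithm in global fields.
\newblock {\em Invent. Math.}, 42:201--224, 1977.

\bibitem{MM}
S.~Mandal and M.~P. Murthy.
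\newblock Ideals as sections of projective modules.
\newblock {\em J. Ramanujan Math. Soc.}, 13:51--62, 1998.

\bibitem{MMR}
N.~Mohan Kumar, M.~P. Murthy, and A.~Roy.
\newblock A cancellation theorem for projective modules over finitely generated rings.
\newblock In {\em Algebraic Geometry and Commutative Algebra, Vol. I}, pages 281--287. Kinokuniya, 1988.

\bibitem{Rosen}
M.~Rosen.
\newblock {\em Number Theory in Function Fields}.
\newblock Springer, 2002.

\bibitem{Srinivas}
V.~Srinivas.
\newblock On the embedding dimension of an affine variety.
\newblock {\em Math. Ann.}, 289:125--132, 1991.

\bibitem{SrinivasSurvey}
V.~Srinivas.
\newblock Some applications of algebraic cycles to affine algebraic geometry.
\newblock In {\em Algebraic Cycles, Sheaves, Shtukas, and Moduli}. Birkh\"auser, 2008.

\bibitem{Whitney}
H.~Whitney.
\newblock The self-intersections of a smooth $n$-manifold in $2n$-space.
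\newblock {\em Ann. of Math.}, 45:220--246, 1944.

\end{thebibliography}

\end{document}
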